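# Homological mirror symmetry for flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove homological mirror symmetry for every flag variety $G/P$, and in particular for every Grassmannian. The monotone Fukaya category is equivalent to the category of matrix factorisations of Rietsch's superpotential. The generators are products of tori and immersed 2-spheres. We also show that every cluster chart of the mirror comes from a monotone Lagrangian torus whose disc potential is Rietsch's superpotential.

## 1. Introduction

Let $G$ be a simply connected simple complex group and $P$ a proper parabolic subgroup. Give $X=G/P$ a monotone Kähler form, and put $N=\dim_{\mathbb C}X$. Let $w$ be the shortest Weyl group element for which $BwP/P$ is open.

Let $\check G$ be the Langlands dual group, with opposite Borel subgroups $\check H\check{\mathcal N}$ and $\check B_-$. Let $\chi=\sum\chi_i$ be the sum of the elementary additive characters of $\check{\mathcal N}$. Rietsch's mirror [Ri], with quantum parameters equal to $1$, is
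$$\check U=\check B_-\cap\check{\mathcal N}\dot w\check{\mathcal N},\qquad W(n_1\dot wn_2)=\chi(n_1)+\chi(n_2).$$
It is often written with $w^{-1}$. The anti-automorphism that fixes the Chevalley generators and inverts $\check H$ identifies the two versions.

Let $\mathcal F_\lambda(X)$ be the monotone Fukaya category over $\mathbb C$ at $\lambda\in\mathbb C$. Its objects are the embedded monotone branes of [Sh] together with the monotone immersed branes of §3.

**Theorem A.** *For every $X=G/P$ and every $\lambda$ there is a quasi-equivalence of idempotent-complete $\mathbb Z/2$-graded categories*
$$D^\pi\mathcal F_\lambda(X)\simeq D^\pi MF(\check U,W-\lambda).$$
*The stabilised skyscraper at a critical point $p$ corresponds to a brane $\mathbb L_p$ on an immersed $(S^2)^m\times T^{N-2m}$. The closed–open map $QH^*(X)\to\bigoplus_\lambda HH^*(\mathcal F_\lambda(X))$ is an isomorphism.*

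No semisimplicity is assumed. For $\mathrm{Gr}(k,n)$ the theorem gives $\binom nk$ mutually orthogonal split-generators, each with a nondegenerate Clifford algebra as endomorphism algebra.

**Theorem B.** *For every seed $s$ of the cluster variety $\check U$ there is an embedded monotone Lagrangian torus $L_s\subset X$. Its space of rank one local systems is identified with the cluster torus of $s$, and its disc potential is the restriction of $W$.*

For Grassmannians, $W$ is the Marsh–Rietsch superpotential [MR]. Thus all the Laurent polynomials produced by Castronovo's mutation procedure [Ca2] are disc potentials, and so are those of the non-Plücker seeds. Theorem B confirms the expectation for general $G/P$ stated in [Ca2, §1.6].

**Previous results.**

- Homological mirror symmetry was known for projective spaces and quadrics (see [Sh]), for $\mathrm{Gr}(k,n)$ with $n$ prime [Ca1], and for $\mathrm{Gr}(2,n)$ with $n$ odd [Ca2, CGSS].
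- The main obstacle, emphasised in [Ca2, CGSS], is that critical points of $W$ can lie outside every cluster torus. Hong–Kim–Lau [HKL] used immersed spheres to reach such points for $\mathrm{Gr}(2,n)$.
- Hu–Shende [HS] proved mirror symmetry for the wrapped Fukaya categories of braid varieties, with an exact torus for each seed. This covers the affine open part $U\subset X$ used below.
- Monotone tori for all seeds were constructed and distinguished in [CKKP, NO]. Their disc potentials were known in special cases: Gelfand–Cetlin tori [NNU], $\mathrm{Gr}(2,n)$ [NU], degenerations with a small resolution [Ca2], and certain type A seeds (see [Ki]).

**Scope.** If $p$ lies in a cluster torus, then $\mathbb L_p$ is an embedded torus. We do not prove that embedded Lagrangians alone always generate; they form a full subcategory, which Theorem A embeds in matrix factorisations. The tori $L_s$ are defined directly, and we do not compare them with tori defined by toric degeneration.

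**Method.** The mirror is covered by products of tori and surfaces $\{uv=1+y,\ y\ne0\}$. Using holomorphic convexity, we place matching local models in $X$. We compare their immersed and embedded Lagrangians, following ideas of Seidel, Pascaleff–Tonkonog [PT] and [HKL]. Finally we count discs in several compactifications of $U$ at once. Discs in $X$ give $W$. Discs in a Bott–Samelson variety give a coordinate system on $\check U$, and this shows that different points give orthogonal objects.

## 2. Cluster coordinates

### 2.1. Seeds

A seed has variables $x_1,\dots,x_N$ and, for each mutable $k$, a monomial $y_k=\prod_lx_l^{b_{lk}}$. Mutation is given by $x_kx_k'=(1+y_k)\prod_lx_l^{[-b_{lk}]_+}$. Frozen variables are inverted. For $a\in\mathbb Z^N$ put $\langle a,y_k\rangle=\sum_la_lb_{lk}$.

Let $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$, let $e_i(t),f_i(t)$ be the simple root subgroups, and let $\Delta_i$ be the principal minor of weight $\omega_i$. Let $\sigma_i(z)=e_i(z)\dot s_i$, which is the image of $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$. Fix a reduced word $i_1\dots i_N$ for $w$, and put
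$$g_{[l,l']}=\sigma_{i_l}(z_l)\cdots\sigma_{i_{l'}}(z_{l'}),\qquad g=g_{[1,N]}.$$
The map $z\mapsto gP$ identifies $\mathbb A^N$ with the open Schubert cell. Define
$$U=\{\Delta_i(g)\ne0\text{ for all }i\}\subset\mathbb A^N\subset X.$$

A *chain* is a sequence of intervals $I_1\subset\dots\subset I_N=[1,N]$ with $|I_k|=k$. Step $k$ adds a letter $j_k$ on the right (sign $\epsilon_k=+1$) or on the left ($\epsilon_k=-1$). The sign $\epsilon_1$ may be chosen freely. Let $k^-$ and $k^+$ be the previous and next steps with the same letter. Put
$$x_k=\Delta_{j_k}(g_{I_k}),\qquad P_k=\prod_{i\ne j_k}\Delta_i(g_{I_k})^{-a_{ij_k}},$$
with $x_{k^-}=1$ if $k^-$ does not exist. The index $k$ is mutable if $k^+$ exists, and then
$$y_k^2=\Big(\frac{P_k}{x_{k^-}^2}\Big)^{\epsilon_k}\Big(\frac{x_{k^+}^2}{P_{k^+}}\Big)^{\epsilon_{k^+}}\prod_{k<l<k^+}\Big(\frac{x_l}{x_{l^-}}\Big)^{\epsilon_la_{j_lj_k}}.$$
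If all signs equal $\epsilon$, this reads $y_k=\big(x_{k^+}P_k/(x_{k^-}P_{k^+})\big)^\epsilon$.

These are the standard seeds of [BFZ, SW]. They do not depend on $\epsilon_1$. Interchanging consecutive steps of opposite signs relabels the seed if their letters differ, and mutates it if their letters agree.

Let $\mathbf d_k$ be the chain that adds the positions $k,\dots,N$ with sign $+$, and then $k-1,\dots,1$ with sign $-$. Here $1\le k\le N+1$.

If $z$ is the coordinate added at step $k$, then
$$x_k=z\,x_{k^-}+(\text{a polynomial in the coordinates added earlier}).\tag{1}$$
Hence $\Omega=\bigwedge d\log x_k=\pm\bigwedge dz_k/\prod_i\Delta_i(g)$ is a volume form on $U$. Up to sign it is independent of the seed.

We use three known facts, for both $G$ and $\check G$.

**(C1)** The ring $\mathcal O(U)$ is the cluster algebra of these seeds. It is locally acyclic and equals the upper cluster algebra [SW, CGGLSS, GLS].

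**(C2)** Let $S$ be a set of mutable indices of a seed $s$, with $b_{ii'}=0$ for all $i,i'\in S$. The open set $U_{s,S}=\{x_j\ne0\text{ for }j\notin S\}$ has coordinates $x_j^{\pm1}$ $(j\notin S)$ and $x_i,x_i'$ $(i\in S)$, subject only to the exchange relations. By local acyclicity these sets cover $U$ [Mu].

**(C3)** For every seed and every mutable $j$ there is $\theta_j\in\mathcal O(U)$ with $x_j\theta_j\in1+y_j\,\mathbb C[y_k:k\text{ mutable}]$.

For (C3), take the theta function with initial monomial $x_j^{-1}$. It is regular because a maximal green sequence exists ([SW] and [GHKK, §8]). A broken line carrying $x_j^{-1}$ can first bend only at a wall whose normal vector has positive $j$-th entry. So every later term is divisible by $y_j$.

### 2.2. Two compactifications

A *compactification* of an affine variety with volume form $(U,\Omega)$ is a smooth projective variety $Z\supset U$ with two properties. The boundary $D=Z\setminus U$ is the support of an effective ample divisor, and $\Omega$ has a simple pole along each component of $D$.

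A component $E$ of $D$ is *good* if there is no nonzero effective curve class $C$ with $C\cdot E\le1$ and $C\cdot E'\le0$ for all other components $E'$.

Let $\tilde X\to X$ be the Bott–Samelson variety of our word. It is a tower of $\mathbb P^1$-bundles $\tilde X_k\to\tilde X_{k-1}$. The complement of $\mathbb A^N$ consists of divisors $E_k$, each pulled back from a section of the $k$-th bundle. In either $X$ or $\tilde X$, let $D_i$ be the closure of the irreducible divisor $\{\Delta_i(g)=0\}$.

**Lemma 2.1.** *Both $X$ and $\tilde X$ are compactifications of $U$. The boundary of $X$ consists of the $D_i$ and the birational images of those $E_k$ for which $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ is simple. All these components are good in $X$, and every $E_k$ is good in $\tilde X$. For $l\le k\le l'$,*
$$\operatorname{ord}_{E_k}\Delta_i(g_{[l,l']})=\langle\alpha_{i_k}^\vee,\ s_{i_k}\cdots s_{i_{l'}}\omega_i\rangle.\tag{2}$$

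*Proof.* We have $\sigma_i(c)=f_i(1/c)\,\alpha_i^\vee(c)\,e_i(-1/c)$. In the seed $\mathbf d_1$, induction gives
$$g_{[1,k]}\in f_{i_1}(\tau_1)\cdots f_{i_k}(\tau_k)\,h_k\,\mathcal N,\qquad\tau_k=\frac{P_k}{x_kx_{k^-}},\qquad\omega_i(h_k)=\Delta_i(g_{[1,k]}).\tag{3}$$
The $\tau_k$ are coordinates on a chart of $\tilde X$ in which $E_k=\{\tau_k=0\}$. They are a unitriangular monomial transform of the $x_k^{-1}$, so $\Omega$ has a simple pole along each $E_k$. Some positive combination of the $E_k$ is ample. Each $D_i\subset\tilde X$ is nef, being pulled back from $G/B$. So $\tilde X$ is a compactification.

The Schubert divisors of $X$ are indexed by the elements $s_jw<w$. These arise by deleting the letter $k$ with $\beta_k=\alpha_j$. So the boundary of $X$ is as stated and is anticanonical. Its components are good because $c_1(X)\ge2$ on every curve.

To prove (2), put $z_k=1/\tau$ and move the factor $\alpha_{i_k}^\vee(1/\tau)e_{i_k}(-\tau)$ of $\sigma_{i_k}(z_k)$ to the right. This changes the later $z$'s into coordinates that are regular along $E_k$. It leaves at the right an element of $B$ with torus part $(s_{i_{l'}}\cdots s_{i_k}\alpha_{i_k}^\vee)(\tau)$. At $\tau=0$ the remaining factor is a product of $\sigma$'s in independent variables, whose principal minors are nonzero by (1). This gives (2).

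Suppose a class $C$ contradicts goodness of $E_k\subset\tilde X$. By nefness, $C\cdot D_i=0$ for all $i$. Intersecting $C$ with the divisors of the functions $\Delta_i(g)$ gives
$$\sum_l(C\cdot E_l)\gamma_l=0,\qquad\gamma_l=s_{i_N}\cdots s_{i_{l+1}}\alpha_{i_l}^\vee.$$
Let $l_0$ be least such that $C$ has nonzero image in $\tilde X_{l_0}$. Then $C\cdot E_l=0$ for $l<l_0$, and $C\cdot E_{l_0}>0$. Hence $l_0=k$, and $\gamma_k$ is a nonnegative combination of the $\gamma_l$ with $l>k$. But $s_{i_{k+1}}\cdots s_{i_N}$ sends $\gamma_k$ to a positive coroot and each such $\gamma_l$ to a negative one. This is a contradiction. ∎

### 2.3. The mirror

Make the same constructions for $\check G$, computing minors in its simply connected cover, and mark them with checks. The resulting open subset of $\mathbb A^N$ is Rietsch's $\check U$. Indeed, $\check z$ corresponds to $\check gn_2$, where $n_2\in\check{\mathcal N}$ is the unique element with $\check gn_2\in\check B_-$. Since $n_1=\check g\dot w^{-1}$ is a product of root subgroup elements with parameters $\check z_k$,
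$$W=\sum_{\beta_k\text{ simple}}\check z_k+\sum_i\chi_i(n_2).\tag{4}$$

View the $\omega_j$ as cocharacters of $\check H$. Following [FG], for a chain $\mathbf d$ and variables $Y_1,\dots,Y_N$ put
$$\Phi_{\mathbf d}=\prod_{k=1}^N\mathsf c_k\,\omega_{j_k}(Y_k^{-1}),\qquad t_k=\prod_{l\ge k,\ j_l=j_k}Y_l.$$
Here $\mathsf c_k=f_{j_k}(1)$ if $\epsilon_k=+1$, and $\mathsf c_k=e_{j_k}(1)$ otherwise. Moving torus factors to the left gives
$$\Phi_{\mathbf d_1}\in\check H\prod_kf_{j_k}(1/t_k),\qquad\Phi_{\mathbf d_{N+1}}\in\check H\prod_ke_{j_k}(t_k).\tag{5}$$

**Lemma 2.2.** *The exchange matrix of each seed of $U$ extends to a matrix $(b_{lk})\in GL_N(\mathbb Z)$ with the following properties. Put $Y_l=\prod_k\check x_k^{b_{lk}}$ in the corresponding seed of $\check U$. Then $Y_k=\check y_k^{-1}$ for mutable $k$, and mutation at $k$ acts by*
$$Y_k'=Y_k^{-1},\qquad Y_l'=Y_lY_k^{[b_{lk}]_+}(1+Y_k)^{-b_{lk}}\quad(l\ne k).\tag{6}$$
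*Moreover $\check H\Phi_{\mathbf d_1}=\check H\check gn_2$.*

*Proof.* In the seed $\mathbf d_1$, define the $Y_l$ by $t_l^{-1}=\check\alpha_{i_l}(\check h_N)\check\tau_l$. The last assertion then follows from (3) and (5). Explicitly,
$$Y_l=\frac{\check x_{l^-}\check P_{l^+}}{\check x_{l^+}\check P_l}.$$
For frozen $l$ we read $\check x_{l^+}$ as $\check x_l$, form $\check P_{l^+}$ from the minors of $\check g$, and put $l^+=\infty$.

For mutable $k$, the exponent of $\check x_k$ in $Y_l$ equals the exponent of $x_l$ in $y_k$. Both are $\pm1$ if $l=k^\pm$. Both are $-a_{j_lj_k}$ if $l<k<l^+<k^+$, both are $a_{j_lj_k}$ if $k<l<k^+<l^+$, and both vanish otherwise. So the exponent matrix of the $Y_l$ extends the exchange matrix.

The $Y_l$ determine the coset $\check H\check gn_2$, and hence the point of $\check U$. So the monomial map $\check x\mapsto Y$ is injective, and its matrix is unimodular.

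For the other seeds, mutate the whole square matrix. This preserves unimodularity, and (6) follows by substituting the exchange relation. ∎

We will use repeatedly that, for mutable $k$,
$$\text{the exponent of }\check x_k\text{ in }Y^a\text{ is }\langle a,y_k\rangle.\tag{7}$$

**Proposition 2.3.**

(a) *In the seed $\mathbf d_{N+1}$, $\chi_i(n_2)=\sum_{j_k=i}t_k$.*

(b) *In the seed $\mathbf d_k$, $\check z_k=Y^{\mathbf v}$, where $\mathbf v_l=\operatorname{ord}_{E_k}x_l$.*

*Proof.* With $c=(1+Y)^{-1}$, a computation in $SL_2$ gives
$$f_j(1)\,\omega_j(Y^{-1})\,e_j(1)=\omega_j(c)\,e_j(1)\,\omega_j(Y)\,f_j(1)\,\omega_j(c)\prod_{i\ne j}\omega_i(cY)^{a_{ij}}.$$
If steps $k,k+1$ have the same letter and signs $+,-$, then $y_k=P_k/(x_{k^-}x_{k^+})$. So this identity is exactly (6). Therefore the coset $\check H\Phi_{\mathbf d}$ is unchanged when consecutive steps of opposite signs are interchanged.

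One obtains $\mathbf d_{k+1}$ from $\mathbf d_k$ by changing the first sign and making such interchanges. Since $f_i(1)=\sigma_i(1)e_i(1)$, it follows that $\Phi_{\mathbf d_k}\in\sigma_{i_k}(1)\check H\Phi_{\mathbf d_{k+1}}$.

Let $n'$ be the product of $e$'s in (5). By descending induction,
$$\Phi_{\mathbf d_k}=\kappa_k\,\sigma_{i_k}(z_k')\cdots\sigma_{i_N}(z_N')\,n',\qquad\kappa_k\in\check H,\quad z_k'=\check\alpha_{i_k}(\kappa_k)^{-1}.$$
For $k=1$, Lemma 2.2 and uniqueness in the Bruhat decomposition give $z'=\check z$ and $n'=n_2$. This proves (a).

Since $f_i(1)\in\check{\mathcal N}\dot s_i\check{\mathcal N}$ and the word is reduced, $\kappa_k$ can be read off from the definition of $\Phi_{\mathbf d_k}$. A variable $\Delta_i(g_{[l,l']})$ with mirror coordinate $Y$ contributes the factor $(s_{i_k}\cdots s_{i_{l'}}\omega_i)(Y^{-1})$. Comparing with (2) proves (b). ∎

## 3. Floer theory

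Let $Z$ be a compactification of some $(U,\Omega)$. Choose a section $\varsigma$ cutting out an ample divisor with support $D$, and a positively curved metric. Then $\phi_Z=-\log\|\varsigma\|^2$ is a potential on $U$ for a Kähler form on $Z$. For $X$ we use the anticanonical divisor $D$ itself. We abbreviate "strictly plurisubharmonic" to "spsh".

### 3.1. Extending potentials

The following interpolation is in the spirit of Duval–Sibony [DS].

**Lemma 3.1.** *Let $O=\{|F_\nu|<1\text{ for all }\nu\}$, for finitely many $F_\nu\in\mathcal O(U)$. Let $\psi$ be spsh on $O$, and let $Q\subset O$ be compact. Then there is an spsh function $\phi$ on $U$ that equals $\varepsilon\psi+\mathrm{const}$ near $Q$, for some $\varepsilon>0$, and equals $\phi_Z$ outside a compact set.*

*Proof.* Adding small multiples of generators of $\mathcal O(U)$ to the $F_\nu$, we may assume that $O$ is relatively compact. Choose $\delta<1$ with $Q\subset\{|F_\nu|<\delta^2\}$, and put $K=\{|F_\nu|\le\delta\}$. Let $h$ be a smooth convex function that vanishes exactly on $(-\infty,2\log\delta]$ and is linear near $+\infty$.

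For $C_2\gg C_1\gg0$, the function $\phi_1=\phi_Z-C_1+C_2\sum h(\log|F_\nu|)$ is less than $\psi$ near $Q$ and greater than $\psi$ near $\partial K$. On $K$, replace $\phi_1$ by its regularised maximum with $\psi$. Regular functions have poles of finite order along $D$, so $\phi_1\le C\phi_Z+C$ for some $C>0$.

Take $\phi$ to be the regularised maximum of $\phi_Z$ and $\varepsilon\phi_1+C_3$, with $\varepsilon C<1$ and $C_3$ large. ∎

### 3.2. Immersed branes

An *exact brane* is a closed connected spin manifold $L$ with a rank one local system and an immersion into $U$ with clean self-intersections. We require the following for some spsh function $\phi$ on $U$.

1. The pullback of $d^c\phi$ has a primitive that takes equal values at points with the same image.
2. $L$ is graded with respect to $\Omega$, and every off-diagonal component of $L\times_UL$ has index at least $1$. Here the index is the lowest degree of the Floer generators that the component contributes.

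A *deformation* is a smooth family of such pairs $(L,\phi)$.

By Lemma 3.1 we may take $\phi=\phi_Z$ outside a compact set. Moser's argument along the segment from $\phi$ to $\phi_Z$ then deforms the brane, by a compactly supported isotopy, to one with $\phi=\phi_Z$.

In $X$, such a brane is monotone. A disc with intersection number $l$ with $D$ has Maslov index $2l$ and, by Stokes' theorem, area proportional to $l$. These are the immersed objects of $\mathcal F_\lambda(X)$.

We use Hamiltonian perturbations as in [Sh], with tame almost complex structures. Each boundary arc of a curve carries a continuous lift to its brane. For the compactness and Fredholm theory of curves with such boundary conditions, see Alston–Bao [AB]. The next lemma adapts their positivity argument.

**Lemma 3.2.** *For generic perturbation data, a moduli space of perturbed holomorphic curves in $X$ of dimension $d\le1$ has the same boundary strata when some branes are immersed exact branes as when all are embedded.*

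*Proof.* A limit curve consists of principal components, which solve the perturbed equation, and bubble trees. The only new possibility is that a principal component jumps between branches of a brane at a point where a tree is attached.

By condition 1, the area of such a tree is a fixed positive multiple of its intersection number $l$ with $D$. So $l\ge1$, and removing the tree lowers the virtual dimension by $2l$. A jump at a free boundary point, through a component of index $i$, counts as an extra input of degree $i$. It changes the dimension by $1-i\le0$.

So whenever there is bubbling, the principal part has virtual dimension at most $d-2<0$. It is regular for generic domain-dependent data, so it does not exist. The one exception is the usual one, a stationary strip. This has no jump, since the endpoints of its chord generically avoid the self-intersections.

In the exceptional case the bubble is a disc with $l=1$ and no jump. Such a disc has minimal area and cannot split. Taking the almost complex structure of the brane to be standard near $D$, the disc is injective near its unique intersection with $D$. These discs are therefore generically regular, and they define the disc count $\mathfrak w(L)$ as usual. ∎

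Embeddedness enters the construction of $\mathcal F_\lambda(X)$, the open–closed maps and the generation criterion [Sh, §2] only through this compactness statement and the count $\mathfrak w(L)=\lambda$. The same holds for the Cardy relation in [Ga]. So the following theorem applies to our category.

**Theorem 3.3** (Ganatra [Ga]; a version is due independently to Sanda). *Let $QH^*(X)_\lambda$ be the generalised $\lambda$-eigenspace of $c_1\star$. Suppose a full subcategory $\mathcal A\subset\mathcal F_\lambda(X)$ is homologically smooth and $\dim HH^{\rm ev}(\mathcal A)\ge\dim QH^{\rm ev}(X)_\lambda$. Then equality holds, $\mathcal A$ split-generates, and the closed–open map is an isomorphism.*

### 3.3. One divisor at a time

For exact branes we use data that are *standard* near $D$: the given complex structure and no Hamiltonian term. In $X$ the operations then split as $\mu=\mu_0+\mu_1+\cdots$, according to intersection number with $D$. The term $\mu_l^k$ has degree $2-k-2l$, and $\mu_0$ counts polygons in $U$.

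Now let $E$ be a good component in any compactification $Z$. Let $\mu_E$ count polygons, and let $\mathfrak w_E(L)$ count discs through a point, that meet $E$ once and miss the other components.

**Lemma 3.4.** *Modulo $t^2$, the operations $\mu_0+t\mu_E$ satisfy the $A_\infty$ relations with curvature $t\,\mathfrak w_E(L)$ times a formal strict unit. The count $\mathfrak w_E(L)$ is invariant under deformation.*

*Proof.* In a Gromov limit, let $C$ be the total class of the sphere components inside $D$. It is effective. All other components meet each component of $D$ nonnegatively. So $C\cdot E\le1$ and $C\cdot E'\le0$ for $E'\ne E$, and goodness gives $C=0$.

Any other bubble has positive area, so it carries the single intersection with $E$. The dimension count of Lemma 3.2 now applies. The usual boundary and cobordism arguments give both assertions. ∎

We also need the argument principle. Let $f\in\mathcal O(U)$ be nonzero on the boundary of one of these curves. Suppose that the curve meets $\{f=0\}$ positively, as it does when the data are standard there. Then the winding number along the boundary satisfies
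$$\operatorname{wind}(f)\ge\operatorname{ord}_Ef.\tag{8}$$
Equality holds only if the curve misses the closure of $\{f=0\}$. For a curve contained in $U$, the same holds with $0$ on the right.

## 4. The local model

### 4.1. The Lagrangians

Let $M=\{uv=1+y\}\subset\mathbb C^2\times\mathbb C^*$, with volume form $d\log u\wedge d\log y$ and potential
$$|u|^2+|v|^2+(\log|y|)^2+c\log|y|.$$
For a simple closed curve $\gamma$ around $0$, put $T_\gamma=\{|u|=|v|,\ y\in\gamma\}$, as in [Au, §5]. On $\{|u|=|v|\}$ the Liouville form is pulled back from the $y$-plane. So $T_\gamma$ is a graded Lagrangian, and it is exact for exactly one value of $c$.

Choose $c$ to suit the unit circle $\gamma_0$. Then $\Sigma=T_{\gamma_0}$ is an immersed sphere with one transverse double point, over $y=-1$. It has constant phase, so both generators at the double point have degree $1$.

Let $\gamma_\pm$ be small exact perturbations of $\gamma_0$ that cross it transversally twice. Choose them so that $-1$ lies inside $\gamma_+$ and outside $\gamma_-$. In $V=M^m\times(\mathbb C^*)^r$, where $2m+r=N$, we obtain exact branes
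$$\mathbb L=\Sigma^m\times(S^1)^r,\qquad T_\pm=T_{\gamma_\pm}^m\times(S^1)^r.$$
Tori carry the standard spin structure.

Take $(s,S)$ as in (C2), with $|S|=m$. By unimodularity, the $y_i$ $(i\in S)$ extend by $\zeta_1,\dots,\zeta_r$ to a basis of the monomials in the $x_j$ with $j\notin S$. Setting $u_i=x_i$ gives $U_{s,S}\cong V$.

Let $Y_i,\xi_i,\eta_j$ be the monomials $Y^a$ dual to the basis $u_i,y_i,\zeta_j$, and put $\xi_i'=(1+Y_i)/\xi_i$. By (7), the $Y_i$ and $\eta_j$ form a basis of the monomials in the $\check x_j$ with $j\notin S$, and $\xi_i$ is $\check x_i$ times such a monomial. Hence
$$\mathcal O(\check U_{s,S})=\mathbb C[\xi_i,\ \xi_i',\ \eta_j^{\pm1},\ (\xi_i\xi_i'-1)^{-1}].\tag{9}$$

Choose a one-parameter subgroup $\varpi$ of the cluster torus for which $y_i$ has weight $0$ if $i\in S$, and every other $y_j$ has positive weight. It acts on $U_{s,S}$. By (C3), $x_j\theta_j-1$ is a sum of eigenfunctions of positive weight for each mutable $j\notin S$.

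Given any compact $Q\subset V$, we compose the identification $V\cong U_{s,S}$ with $\varpi(\varepsilon)$, for small $\varepsilon>0$. This achieves
$$|x_j\theta_j-1|<\tfrac12\ \text{ on }Q,\qquad\text{for all mutable }j\notin S.\tag{10}$$
These inequalities define an open subset of $U$ contained in $U_{s,S}$. By Lemma 3.1, $\mathbb L$ and $T_\pm$ become exact branes in $U$.

Taking $S=\emptyset$ gives the torus
$$L_s=\{|x_l|=\varrho_l\text{ for all }l\},$$
where the radii are chosen so that all $|y_k|$ are small. The allowed radii form a connected set and the allowed potentials form a convex set. So $L_s$ is well defined up to Hamiltonian isotopy in $X$. A loop on which the $x_l$ have winding numbers $a_l$ is given the weight $Y^a$.

**Lemma 4.1.** *For $Q$ large and $\varepsilon$ small, $T_-$ deforms to $L_s$. If $S=\{k\}$, then $T_+$ deforms to $L_{\mu_ks}$. A class $a$ on $T_+$ has winding number $-a_k+\sum_l[b_{lk}]_+a_l$ for $x_k'$.*

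*Proof.* Varying $c$, deform $\gamma_-$ in the complement of $-1$ to the circle $|y|=\varrho$. As $\varrho\to0$, the torus converges smoothly to the unit torus in the coordinates $(u,y/\varrho,\zeta)$. For small $\varrho$, join it to the unit torus by a small compactly supported isotopy, and transport the potential $\sum(\log|\cdot|)^2$ along this isotopy. All $|y_j|$ stay small, so (C3) and Lemma 3.1 give a deformation in $U$.

For $T_+$, let $\varrho\to\infty$ and use $(v/\sqrt\varrho,y/\varrho,\zeta)$. These are monomial coordinates for $\mu_ks$. Here $y_k'=1/y_k$ is small. So are the $y_j'=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}$, once $\varepsilon$ is small. The last claim follows from the exchange relation, because $|y_k|>1$. ∎

### 4.2. Test divisors

Compactify $V$ to $(\mathbb P^2)^m\times(\mathbb P^1)^r$. The components $\Xi_i=\{y_i=0\}$ and $\Xi_j''=\{\zeta_j=0\}$ are good. Applying the involution $(u,v,y)\mapsto(u,v/y,1/y)$ in the $i$-th factor gives another compactification, with a good component $\Xi_i'$. We call these $N$ components the *model divisors*. Their disc counts are:

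| | $\Xi_i$ | $\Xi_i'$ | $\Xi_j''$ |
|---|---|---|---|
| $T_-$ | $\xi_i$ | $(1+Y_i)/\xi_i$ | $\eta_j$ |
| $T_+$ | $\xi_i(1+Y_i)$ | $1/\xi_i$ | $\eta_j$ |

The first column records the discs of the Chekanov and Clifford tori in $\mathbb C^2$ [Au, §5]. The second column follows from the first. Indeed, as in Lemma 4.1, $T_{\gamma_\pm}$ deforms to $\{|u|=1,\ |y|=\varrho^{\pm1}\}$ for large $\varrho$, and the involution exchanges these two tori.

Fix a finite list of *test divisors*. It consists of the model divisors and some good components of compactifications of $U$.

The curves $\gamma_0$ and $\gamma_\pm$ bound two bigons. Let $\mathsf B_1$ be the one with $-1$ on its boundary, and $\mathsf B_0$ the other. Choose interior points $c_0\in\mathsf B_0$ and $c_1\in\mathsf B_1$, away from all three curves.

We use one set of perturbation data for all test divisors, with these properties.

- The Hamiltonians are supported in the interior of $Q$. Near the branes they are small sums of functions of the factors, chosen to give the fewest generators.
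- The almost complex structures are small perturbations of the standard one, compactly supported in $V\setminus\bigcup_{j\notin S}\{\theta_j=0\}$.
- The hypersurfaces $\{y_i=c_0\}$ and $\{y_i=c_1\}$ are almost complex, and the Hamiltonian vector fields are tangent to them.

Generic data of this kind are regular. This is because each polygon has its boundary in the interior of $Q$, and each disc is injective near its intersection with $D$.

By (10), $x_j\theta_j$ has winding number zero on the boundary of every polygon. So by (8), a polygon in $U$ misses $\{x_j=0\}$ for $j\notin S$. Hence $\mu_0$ is the same in $U$ as in $V$.

The explicit counts of strips and triangles needed below are maps induced on homology, and are unchanged by continuation. We may therefore compute them with split data, one factor at a time, in the Morse–Bott limit.

### 4.3. The Floer algebra of $\mathbb L$

Give $\mathbb L$ a local system with holonomies $\rho_1,\dots,\rho_r$. Let $A=CF^*(\mathbb L,\mathbb L)$, so that $\dim A^k=\binom Nk$.

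**Proposition 4.2.** *The $A_\infty$ algebra $(A,\mu_0)$ is minimal and isomorphic to the exterior algebra on $A^1$. The maps $\mu_E^1:A^1\to A^0=\mathbb C$ of the $N$ model divisors form a basis of $(A^1)^*$.*

*Proof.* The complex $CF(\Sigma,\Sigma)$ has generators $1,o_+,o_-,[pt]$ of degrees $0,1,1,2$. The winding number of $y$ on the boundary of a polygon is its signed number of corners at $o_\pm$. This number is $0$, $1$ and $-1$ for $\mu_0$, $\mu_\Xi$ and $\mu_{\Xi'}$ respectively. So $\mu_0^1=0$ and, with suitable labels, $\mu_\Xi^1(o_-)=\mu_{\Xi'}^1(o_+)=0$.

The map $\mu_\Xi^1$ is the Floer differential of $\Sigma$ in $\mathbb C^2$. Here we use a potential equal to $|u|^2+|v|^2-\log|y|$ outside a compact subset of $M$, which the proof of Lemma 3.1 provides. The resulting form on $\mathbb C^2$ is standard by Moser's argument, so $\Sigma$ is displaceable and $1$ is exact. Hence $\mu_\Xi^1(o_+)\ne0$.

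The same argument applies to $\Xi'$ and to $S^1\subset\mathbb C$. The Künneth formula now gives $\mu_0^1=0$ on $A$, together with the second assertion.

Call the $N$ maps $\partial_1,\dots,\partial_N$. By Lemma 3.4 they are derivations of $(A,\mu_0^2)$ of degree $-1$. Let $o_1,\dots,o_N$ be the dual basis of $A^1$. Applying the $\partial_\nu$ shows that the ordered square-free monomials in the $o_\nu$ are independent. So they form a basis, and only scalars are killed by every $\partial_\nu$. For $o\in A^1$, every $\partial_\nu$ kills $o^2$, so $o^2=0$. Thus $(A,\mu_0^2)$ is the exterior algebra.

Suppose inductively that $\mu_0^j=0$ for $2<j<k$, where $k\ge3$. By the Hochschild–Kostant–Rosenberg theorem, the Hochschild class of $\mu_0^k$ is a polynomial bivector field on $A^1$, and the class of $\partial_\nu$ is a linear coordinate. Lemma 3.4, applied with $k$ inputs, says that $[\mu_0^k,\partial_\nu]$ is a coboundary. So the contraction of the bivector with every coordinate differential vanishes, and the bivector is zero. Hence a formal diffeomorphism removes $\mu_0^k$. These diffeomorphisms converge in the length filtration. ∎

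Let $R=\mathbb C[[\mathsf b_1,\dots,\mathsf b_N]]$ and $\mathsf b=\sum\mathsf b_\nu o_\nu$. By Proposition 4.2, $\sum_k\mu_0^k(\mathsf b,\dots,\mathsf b)=0$. Let $1_{\mathsf b}\in A^0\otimes R$ be the idempotent of the $\mathsf b$-deformed product that reduces to $1$.

For a test divisor $E$, define $\mathfrak W_E\in R$ by
$$\sum_{k\ge1}\mu_E^k(\mathsf b,\dots,\mathsf b)=\big(\mathfrak W_E-\mathfrak w_E(\mathbb L)\big)\,1_{\mathsf b}.$$
This makes sense because the left side has degree $0$. An $A_\infty$ isomorphism changes $\mathfrak W_E$ only by a formal change of variables.

For the model divisors $\Xi_i,\Xi_i',\Xi_j''$, the constant terms are $0,0,\rho_j$. The first two vanish because $y_i$ has winding number zero on every loop in the domain of $\mathbb L$. By Proposition 4.2, the linear terms are the coordinates $\mathsf b_\nu$.

### 4.4. Comparison with the tori

**Proposition 4.3.** *There are injective homomorphisms $\Psi_\pm:\mathbb C[H_1(T_\pm)]\to\operatorname{Frac}R$ such that $\Psi_\pm(\mathfrak w_E(T_\pm))=\mathfrak W_E$ for every test divisor $E$.*

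*Proof.* Write $T=T_\pm$ and $\gamma=\gamma_\pm$, and give $T$ the universal local system. Its coefficient ring is $\Lambda[\xi_i^{\pm1}]$, where $\Lambda=\mathbb C[Y_i^{\pm1},\eta_j^{\pm1}]$. We trivialise it so that the exponent of $\xi_i$ counts passages through a point of $\gamma\cap\partial\mathsf B_0$.

The intersection $\Sigma\cap T_\gamma$ consists of two circles. After a shift of grading, the *lower* circle contributes generators of degrees $0,1$, and the *upper* circle contributes generators of degrees $1,2$.

So $CF(\mathbb L,T)$ vanishes in negative degrees and has one generator $q_0$ in degree $0$. In degree $1$ it has generators $q_1,\dots,q_N$. For $i\le m$, the generator $q_i$ is upper in the $i$-th factor. The others are the Morse generators on the torus $T^{m+r}$ that is lower in every factor.

Let $d_0$ and $d_E$ be the operators on this complex obtained from $\mu_0$ and $\mu_E$ by inserting any number of copies of $\mathsf b$.

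*Step 1: the exponents of $\xi_i$ are bounded.* For a polygon, let $\ell,\ell_0,\ell_1$ be the winding numbers of its boundary under $y_i$ about $0,c_0,c_1$. Compare multiplicities along the four arcs of $\gamma_0\cup\gamma$. This gives three facts.

- We have $\ell_0+\ell_1=\ell+\delta$. Here $\delta=1$ if the input is lower and the output is upper in factor $i$, $\delta=-1$ in the reverse case, and $\delta=0$ otherwise.
- The exponent of $\xi_i$ is $\pm\ell_0$ or $\pm(\ell-\ell_0)$.
- The signed number of double-point inputs in factor $i$ is $\pm\ell_1$ or $\pm(\ell-\ell_1)$.

Apply (8) to $x_j$ and $\theta_j$ for mutable $j\notin S$, and to the frozen variables and their inverses. This bounds the winding numbers of all $x_j$ with $j\notin S$ on both sides, and hence bounds $\ell$.

Next apply (8) to the regular functions $(y_i-c_\nu)\prod_lx_l^{[-b_{li}]_+}$. This bounds $\ell_0$ and $\ell_1$ below, and the first fact then bounds them above. For a model divisor the same argument applies in $V$, where the $x_j$ are units.

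These bounds do not depend on the number of inputs. So all matrix coefficients lie in the ring $\Lambda[[\mathsf b]][\xi_1^{\pm1},\dots,\xi_m^{\pm1}]$.

*Step 2: solving $d_0q_0=0$.* For a polygon in $V$ we have $\ell=0$ and $\ell_0,\ell_1\ge0$. Therefore
$$d_0q_0=\sum_{i\le m}(F_i\,\xi_i^{\pm1}+G_i)\,q_i+\sum_{\nu>m}H_\nu\,q_\nu,\qquad F_i,G_i,H_\nu\in\Lambda[[\mathsf b]].$$
The series $F_i$ counts polygons covering $\mathsf B_0$ in factor $i$, and $G_i$ counts those covering $\mathsf B_1$. The latter need a double-point input, so $G_i$ vanishes at $\mathsf b=0$.

At $\mathsf b=0$, the $H_\nu$ are the coefficients of the twisted Morse differential of $T^{m+r}$. They vanish transversally at a single point $p_0\in\operatorname{Spec}\Lambda$.

We now compute the leading terms of $F_i$ and $G_i$, as in [HKL]. A holomorphic section over either bigon with $|u|=|v|$ on the boundary has $u/v$ constant. So it is
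$$(u,v)=\big(e^{i\vartheta}\sqrt{1+y},\ e^{-i\vartheta}\sqrt{1+y}\big).$$
These sections are regular, since the linearised problem is that of a holomorphic function with imaginary boundary values. They form a circle, which evaluates diffeomorphically onto both intersection circles. Over $\mathsf B_0$ they are strips. Over $\mathsf B_1$ they are triangles with a corner at the double point.

So at $p_0$, the series $F_i$ has nonzero constant term and $G_i$ has nonzero linear term.

By the formal implicit function theorem, there is a continuous $R$-algebra map $\Psi:\Lambda[[\mathsf b]]\to R$, centred at $p_0$, that kills all $H_\nu$. Then $\Psi(F_i)$ is a unit and $\Psi(G_i)\ne0$. Extend $\Psi$ to a map into $\operatorname{Frac}R$ by
$$\Psi(\xi_i)^{\pm1}=-\Psi(G_i)/\Psi(F_i).$$
By Step 1, $\Psi$ can be applied to all our operators. By construction it kills $d_0q_0$.

*Step 3: comparing potentials.* Lemma 3.4 gives
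$$\pm(d_Ed_0+d_0d_E)q_0=\big(\mathfrak W_E-\mathfrak w_E(\mathbb L)\big)\,1_{\mathsf b}\cdot q_0+\big(\mathfrak w_E(\mathbb L)-\mathfrak w_E(T)\big)q_0.$$
The element $d_Eq_0$ has degree $-1$, so it vanishes. Hence the left side vanishes after applying $\Psi$.

Write $1_{\mathsf b}\cdot q_0=\kappa q_0$, with $\kappa\in\Lambda[[\mathsf b]]$. The unit acts as the identity on the local Floer cohomology of $T^{m+r}$, so $\kappa(p_0,0)=1$. After applying $\Psi$, the element $q_0$ is a nonzero cohomology class, so $\Psi(\kappa)$ is idempotent. Thus $\Psi(\kappa)=1$, and $\Psi(\mathfrak w_E(T))=\mathfrak W_E$.

Finally, the image of $\mathbb C[H_1(T)]$ contains the $N$ series $\mathfrak W_E$ of the model divisors. These are algebraically independent, so $\Psi$ is injective. ∎

**Corollary 4.4.** *Let $E$ be a good component of a compactification of $U$.*

(a) *There is $W_E\in\mathcal O(\check U)$ whose expansion in every seed $s$ is $\mathfrak w_E(L_s)$.*

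(b) *Let $p\in\check U_{s,S}$ satisfy $\xi_i(p)=\xi_i'(p)=0$ for all $i\in S$. Let $\mathbb L_p$ be $\mathbb L$ with holonomies $\rho_j=\eta_j(p)$. There is an isomorphism $\hat{\mathcal O}_{\check U,p}\cong R$ that sends $W_E$ to $\mathfrak W_E$ for all such test divisors $E$. In particular, $\mathfrak w_E(\mathbb L_p)=W_E(p)$.*

*Proof.* (a) Take $S=\{k\}$. The table and Proposition 4.3 give
$$\Psi_-(\xi_k)=\Psi_+(\xi_k(1+Y_k)),\qquad\Psi_-(Y_k)=\Psi_+(Y_k),\qquad\Psi_-(\eta_j)=\Psi_+(\eta_j).$$
By injectivity, $\mathfrak w_E(T_+)$ is obtained from $\mathfrak w_E(T_-)$ by the substitution $Y^a\mapsto Y^a(1+Y_k)^{\langle a,y_k\rangle}$. With the change of basis in Lemma 4.1, this is (6). So the $\mathfrak w_E(L_s)$ are expansions of one rational function. It is Laurent in every seed, hence regular by (C1).

(b) By (9), the functions $\xi_i,\ \xi_i',\ \eta_j-\rho_j$ are local coordinates at $p$. By the table and §4.3, $\Psi_-$ sends them to a system of coordinates of $R$. ∎

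## 5. The disc potentials

**Lemma 5.1.** *Let $E$ be good, let $s$ be a seed, and put $\mathbf v_l=\operatorname{ord}_Ex_l$. The coefficient of $Y^{\mathbf v}$ in $W_E$ is $1$. If $\langle\mathbf v,y_k\rangle\ge0$ for all mutable $k$, then $W_E=Y^{\mathbf v}$.*

The hypothesis in the second sentence is the optimised seed condition of [GHKK].

*Proof.* Choose a basis $\mathsf m_1,\dots,\mathsf m_N$ of the monomials in the $x_l$ such that $\mathsf m_2,\dots,\mathsf m_N$ have order $0$ along $E$, and $\mathsf m_1$ has order at least $0$. Since $\Omega$ has a pole along $E$, the order of $\mathsf m_1$ is positive, and $\mathsf m_2,\dots,\mathsf m_N$ are algebraically independent on $E$. Hence $\operatorname{ord}_E$ is the $\mathsf m_1$-adic valuation. So near a general point of $E$, the $\mathsf m_l$ identify $Z$ with an open subset of $\mathbb C\times(\mathbb C^*)^{N-1}$.

Use the standard complex structure, for which goodness excludes sphere bubbles. Consider a disc with coordinate $z$ and boundary class $a$ that meets $E$ at $z=0$. By (8), $a_l\ge\mathbf v_l$.

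If $a=\mathbf v$, then $x_lz^{-\mathbf v_l}$ is holomorphic, nowhere zero, and of constant modulus on the boundary. So it is constant. Through a general point of $L_s$ there is therefore exactly one such disc. It is the standard disc in $\mathbb C\times(\mathbb C^*)^{N-1}$, which is regular and counts as $+1$.

Under the extra hypothesis, (C3) gives $\operatorname{ord}_E\theta_l\ge-\mathbf v_l$. Since $\theta_l$ has winding number $-a_l$, inequality (8) gives $a_l\le\mathbf v_l$. For frozen $l$, use $x_l^{-1}$ in place of $\theta_l$. So $a=\mathbf v$ for every disc. ∎

**Proposition 5.2.** *We have $W_{E_k}=\check z_k$, whether computed in $\tilde X$ or, when $\beta_k$ is simple, in $X$. In $X$ we have $W_{D_i}=\chi_i(n_2)$.*

*Proof.* In the seed $\mathbf d_k$, the monomial $Y^{\mathbf v}=\check z_k$ of Proposition 2.3(b) is regular on $\check U$. So it has nonnegative exponents in the mutable variables. By (7), the hypothesis of Lemma 5.1 holds, and $W_{E_k}=\check z_k$.

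For $D_i$, use the seed $\mathbf d_{N+1}$. There $y_k$ is $x_{k^+}^{-1}$ times a monomial in earlier variables, so we may take $\varrho_1\ll\dots\ll\varrho_N$. By (1), the coordinate $z$ added at step $k$ then has the same winding number as $x_k/x_{k^-}$. It is regular along $D_i$, so (8) gives $a_k\ge a_{k^-}$, where $a_{k^-}=0$ if $k^-$ does not exist.

The frozen variable $\Delta_j(g)$ has winding number $\delta_{ij}$. It follows that
$$W_{D_i}=\sum_{j_k=i}c_kt_k$$
for some constants $c_k$.

For the frozen index $k$ with $j_k=i$, equation (1) shows that $t_k=Y^{\mathbf v}$. So $c_k=1$ by Lemma 5.1.

Let $k$ be mutable with $j_k=i$. By (7), $\check x_k$ has exponent $-1$ in $t_k$ and $t_{k^+}$, and exponent $0$ in the other terms. Since $W_{D_i}$ stays Laurent after mutation at $k$, the sum $t_{k^+}(c_{k^+}+c_kY_k)$ is divisible by $1+Y_k$. So $c_k=c_{k^+}$. Thus all $c_k$ equal $1$, and Proposition 2.3(a) finishes the proof. ∎

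**Proof of Theorem B.** A Maslov index $2$ disc on $L_s$ meets $X\setminus U$ exactly once. So the disc potential is the sum of the $W_E$ over the boundary components of $X$. By Lemma 2.1, Proposition 5.2 and (4), this sum is $W$. ∎

## 6. Proof of Theorem A

We use three further known results.

**(R1)** The Jacobian ring of $W$ is isomorphic to $QH^*(X)$ at quantum parameters $1$ (Rietsch [Ri] and Peterson; see Chow [Ch] for a proof for all $G/P$). In particular, the critical points of $W$ are isolated, and their Milnor numbers sum to $\dim H^*(X)$.

**(R2)** Consider a minimal, unital, $\mathbb Z/2$-graded $A_\infty$ structure obtained from an exterior algebra by adding operations of strictly lower degree. Let $\mathfrak P(\mathsf b)\cdot1=\sum_k\mu^k(\mathsf b,\dots,\mathsf b)$. This algebra is quasi-isomorphic to the endomorphism algebra of the stabilised residue field in $MF(R,\mathfrak P)$ (J. Smith [Sm]).

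**(R3)** For an isolated singularity, that endomorphism algebra is homologically smooth, and its Hochschild cohomology is the Jacobian ring, in even degree [Dy]. The stabilised skyscrapers at the critical points in $W^{-1}(\lambda)$ are mutually orthogonal and split-generate $MF(\check U,W-\lambda)$. Their endomorphism algebras can be computed in the completed local rings [Dy, Or].

*The objects.* Let $p$ be a critical point of $W$. By (C2), choose $(s,S)$ with $p\in\check U_{s,S}$ and $|S|$ minimal. If $\xi_i(p)\ne0$, we could remove $i$ from $S$. If $\xi_i'(p)\ne0$, we could do so after mutating at $i$. So both vanish for all $i\in S$.

Corollary 4.4(b) therefore provides a brane $\mathbb L_p$. Transported to $X$, it is an object of $\mathcal F_{W(p)}(X)$.

*Endomorphisms.* By Proposition 4.2, the Floer algebra of $\mathbb L_p$ in $X$ is, after a formal diffeomorphism, an exterior algebra plus operations of lower degree. Only $\mu_1=\sum_E\mu_E$ contributes to $\mathfrak P$, for degree reasons. By Corollary 4.4(b) and Theorem B, $\mathfrak P$ is the germ of $W-W(p)$ at $p$, in suitable coordinates.

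Since $dW(p)=0$, the differential $\mu^1$ kills $A^1$. It also kills $A^0$, and these two subspaces generate $A$ under $\mu^2$. So $\mu^1=0$ by the Leibniz rule. By (R2), this algebra is quasi-isomorphic to the endomorphism algebra of the stabilised skyscraper at $p$.

*Orthogonality.* Let $p\ne p'$ be critical points with the same critical value. Choose $k$ with $\check z_k(p)\ne\check z_k(p')$.

By Lemma 3.1, $\tilde X$ has a Kähler potential that agrees with $\phi_X$, up to scale and a constant, on any given compact subset of $U$. So we may apply Lemma 3.4 to both branes and the divisor $E_k\subset\tilde X$. On $CF(\mathbb L_p,\mathbb L_{p'})$, Corollary 4.4(b) and Proposition 5.2 give
$$\mu_0^1\mu_{E_k}^1+\mu_{E_k}^1\mu_0^1=\pm\big(\check z_k(p)-\check z_k(p')\big)\,\mathrm{id}.$$
Thus $\mu_0^1$ is acyclic. The differential in $X$ is $\mu_0^1$ plus terms of lower degree, so it is acyclic too.

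*Generation.* Let $\mathcal A_\lambda\subset\mathcal F_\lambda(X)$ be the full subcategory of the $\mathbb L_p$ with $W(p)=\lambda$. By the two preceding steps and (R3),
$$D^\pi\mathcal A_\lambda\simeq D^\pi MF(\check U,W-\lambda).$$
Moreover $\mathcal A_\lambda$ is homologically smooth, and $m_\lambda=\dim HH^{\rm ev}(\mathcal A_\lambda)$ is the sum of the Milnor numbers in $W^{-1}(\lambda)$.

The cohomology of $X$ is even. Theorem 3.3 rules out $m_\lambda>\dim QH^*(X)_\lambda$. By (R1), the two sides have the same sum over all $\lambda$. Hence they are equal for every $\lambda$.

Theorem 3.3 now shows that $\mathcal A_\lambda$ split-generates $\mathcal F_\lambda(X)$ and that the closed–open map is an isomorphism. If $\lambda$ is not a critical value, then $QH^*(X)_\lambda=0$ and both categories vanish. ∎

## References

- [AB] G. Alston, E. Bao, *Exact, graded, immersed Lagrangians and Floer theory*, arXiv:1407.3871.
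- [Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).
- [BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. 126 (2005).
- [Ca1] M. Castronovo, *Fukaya category of Grassmannians: rectangles*, Adv. Math. 372 (2020).
- [Ca2] M. Castronovo, *Exotic Lagrangian tori in Grassmannians*, arXiv:1910.10888.
- [CGGLSS] R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, *Cluster structures on braid varieties*, arXiv:2207.11607.
- [CGSS] M. Castronovo, M. Gorsky, J. Simental, D. Speyer, *Cluster deep loci and mirror symmetry*, arXiv:2402.16970.
- [Ch] C. H. Chow, *The $D_\hbar$-module mirror conjecture for flag varieties*, arXiv:2311.15523.
- [CKKP] Y. Cho, M. Kim, Y. Kim, E. Park, *Cluster algebras and monotone Lagrangian tori*, arXiv:2401.00252.
- [DS] J. Duval, N. Sibony, *Polynomial convexity, rational convexity, and currents*, Duke Math. J. 79 (1995).
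- [Dy] T. Dyckerhoff, *Compact generators in categories of matrix factorizations*, Duke Math. J. 159 (2011).
- [FG] V. Fock, A. Goncharov, *Cluster $\mathcal X$-varieties, amalgamation, and Poisson–Lie groups*, Progr. Math. 253 (2006).
- [Ga] S. Ganatra, *Automatically generating Fukaya categories and computing quantum cohomology*, arXiv:1605.07702.
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
- [GLS] P. Galashin, T. Lam, M. Sherman-Bennett, *Braid variety cluster structures, II: general type*, arXiv:2301.07268.
- [HKL] H. Hong, Y. Kim, S.-C. Lau, *Immersed two-spheres and SYZ with application to Grassmannians*, arXiv:1805.11738.
- [HS] M. Hu, V. Shende, *On sinks and mirrors*, arXiv:2611.11660.
- [Ki] Y. Kim, *Lifting holomorphic disks from flag varieties to basic affine spaces*, arXiv:2608.15571.
- [MR] B. Marsh, K. Rietsch, *The B-model connection and mirror symmetry for Grassmannians*, Adv. Math. 366 (2020).
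- [Mu] G. Muller, *$\mathcal A=\mathcal U$ for locally acyclic cluster algebras*, SIGMA 10 (2014).
- [NNU] T. Nishinou, Y. Nohara, K. Ueda, *Toric degenerations of Gelfand–Cetlin systems and potential functions*, Adv. Math. 224 (2010).
- [NO] *Newton–Okounkov bodies of partial flag varieties via cluster algebras*, arXiv:2606.08570.
- [NU] Y. Nohara, K. Ueda, *Potential functions on Grassmannians of planes and cluster transformations*, arXiv:1711.04456.
- [Or] D. Orlov, *Formal completions and idempotent completions of triangulated categories of singularities*, Adv. Math. 226 (2011).
- [PT] J. Pascaleff, D. Tonkonog, *The wall-crossing formula and Lagrangian mutations*, arXiv:1711.03209.
- [Ri] K. Rietsch, *A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$*, Adv. Math. 217 (2008).
- [Sh] N. Sheridan, *On the Fukaya category of a Fano hypersurface in projective space*, Publ. Math. IHÉS 124 (2016).
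- [Sm] J. Smith, *Superfiltered $A_\infty$-deformations of the exterior algebra, and local mirror symmetry*, arXiv:1910.01096.
- [SW] L. Shen, D. Weng, *Cluster structures on double Bott–Samelson cells*, Forum Math. Sigma 9 (2021).
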